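# Finite type invariants, clasper equivalence of links, and orientation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two links in $S^3$ have the same finite type invariants if and only if they are $C_n$-equivalent for every $n$. This solves the integral form of a problem of Habegger and Meilhan. We show that finite type invariants detect the orientation of two-component links over $\mathbb F_p$, and of three-component links over $\mathbb Q$. Finally, for every odd prime $p$ we construct an $\mathbb F_p$-valued weight system for knots that distinguishes a chord diagram from its reverse. Thus the conjecture that all chord diagrams are reversible modulo the four-term relation is false over $\mathbb Z$.

## 1. Introduction

Links are ordered, oriented and contained in $S^3$. Let $\mathcal L_m$ be the set of $m$-component links, and let $J_n\subset\mathbb Z\mathcal L_m$ be spanned by the alternating sums over $n$ crossing changes. A *finite type invariant* of degree $\le n$ is a homomorphism from $\mathbb Z\mathcal L_m/J_{n+1}$ to an abelian group. All abelian groups are allowed unless one is specified. We write $\bar L$ for $L$ with all orientations reversed.

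### Previous results

**Clasper equivalence.** The relation of $C_n$-equivalence is generated by surgery on tree claspers of degree $n$. If $L$ and $L'$ are $C_n$-equivalent, then $L-L'\in J_n$. Goussarov and Habiro proved the converse for knots [G, H1]. For string links, Massuyeau showed that the invariants up to some larger degree determine the $C_n$-class [Ma].

For closed links, information is lost in each degree. For $n\ge2$, invariants of degree $<2n$ do not distinguish an $(n+1)$-component Brunnian link from the unlink [H2]. Habiro and Meilhan showed that integer-valued invariants of degree $2n$ see only quadratic forms in its Milnor invariants of length $n+1$ [HM]. Habegger and Meilhan asked whether all degrees together recapture the lost information, either rationally or integrally [HbM, §5, last problem].

There is a parallel question for link-homotopy. With at most five components, the rational finite type link-homotopy invariants are just the polynomials in the linking numbers [MT]. Lin asked about a complete set of polynomial link-homotopy invariants [L3].

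**Orientation.** Lin found a finite type invariant that detects the orientation of six-component links [L3]. Orientation is also detected for two-component *string* links [DK], and for closed links under a modified definition of finite type [L2]. To our knowledge, the question has remained open for closed links with two to five components.

For knots, rational invariants fail to detect orientation exactly when every chord diagram equals its reverse modulo the four-term relation over $\mathbb Q$. This is the *odd Vassiliev conjecture*; see [B1, CDM, Ku]. It holds up to degree 12 [Kn] and for Jacobi diagrams with at most four loops [MO, Ku].

### New results

**Theorem A.** *If two $m$-component links are not $C_n$-equivalent, then for some prime $p$ they are distinguished by an $\mathbb F_p$-valued finite type invariant that is constant on $C_n$-classes. The same holds with link-homotopy in place of $C_n$-equivalence. Consequently:*

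1. *Two links have the same finite type invariants if and only if they are $C_n$-equivalent for every $n$.*
2. *Finite type link-homotopy invariants classify links up to link-homotopy.*

This answers the integral form of the Habegger–Meilhan problem, and Lin's question over finite fields. It also shows that finite type invariants separate links if and only if the relations $C_n$ do. In contrast with knots and string links, the degree needed cannot be bounded in terms of $m$ and $n$ (Proposition 2.1).

**Theorem B.**

1. *For every $m\ge2$ and every odd prime $p$, some $\mathbb F_p$-valued finite type invariant distinguishes an $m$-component link from its reverse.*
2. *For every $m\ge3$, some $\mathbb Q$-valued finite type invariant does so.*

Let $\mathcal A_n$ be the abelian group generated by diagrams with $n$ chords on an oriented circle, modulo the four-term and one-term relations. Write $\bar C$ for the diagram $C$ with the circle reversed.

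**Theorem C.** *For every odd prime $p$ there are an integer $n<28p^2$, a chord diagram $C$ with $n$ chords, and a homomorphism $w:\mathcal A_n\to\mathbb F_p$ such that $w(C)\ne w(\bar C)$.*

For knots there is a natural surjection $\mathcal A_n\to J_n/J_{n+1}$, which is a rational isomorphism by Kontsevich's theorem [B1]. It is an old problem whether it is injective, and whether $\mathcal A_n$ is torsion-free [O, §2].

**Corollary D.**

1. *Either rational finite type invariants detect the orientation of some knot, or $\bigoplus_n\mathcal A_n$ has $p$-torsion for every odd prime $p$.*
2. *Either finite type invariants detect the orientation of some knot, or $\mathcal A_n\to J_n/J_{n+1}$ is not injective for some $n$.*

We do not decide which alternatives hold. In particular, we do not prove that the weight systems of Theorem C come from knot invariants. The rational Habegger–Meilhan problem and the rational orientation problem for two components are also left open.

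## 2. Proof of Theorem A

Let $SL(k)$ be the monoid of $k$-component string links, and let $\hat\sigma$ be the closure of $\sigma$. We use four known results.

**(a)** The quotient $SL(k)/C_n$ is a finitely generated nilpotent group [H1, Theorem 5.4]. The group of $k$-component string links up to link-homotopy is a quotient of $SL(k)/C_k$ ([H1, Theorem 7.2] and [HL1]).

**(b)** In the group ring of $SL(k)/C_n$, the image of $J_N$ is spanned by the products $(g_1-1)\cdots(g_l-1)$ in which $g_i$ is $C_{k_i}$-equivalent to $1$ and $\sum k_i\ge N$. See [H1, Proposition 6.10] and compare [Ma, §3].

**(c)** Let $E$ be $C_n$-equivalence or link-homotopy. The group $G=SL(2m)/E$ acts on the set $Y=SL(m)/E$. The juxtaposition $g_\sigma=1_m\otimes\sigma$ satisfies $g_\sigma\cdot1_m=\sigma$. There is a subgroup $H\le G$ such that closure induces a bijection $H\backslash Y\to\mathcal L_m/E$. See [HL1] and [HbM, §§3–4].

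**(d)** In a finitely generated nilpotent group, the product of two subgroups is closed in the profinite topology [LW]. By translation, every double coset is closed.

The use of modular group rings below follows Massuyeau's treatment of string links. The new step is to apply them to double cosets.

*Proof of Theorem A.* Take $E,G,Y,H$ as in (c), and let $K\le G$ be the stabilizer of $1_m\in Y$. Then
$$
\hat\sigma\sim_E\hat\tau\quad\Longleftrightarrow\quad g_\tau\in Hg_\sigma K. \tag{1}
$$
Suppose that $L=\hat\sigma$ and $L'=\hat\sigma'$ are not $E$-equivalent. By (a) and (d), there is a finite quotient $Q$ of $G$ in which the image of $g_{\sigma'}$ lies outside the image of $Hg_\sigma K$.

The group $Q$ is nilpotent, so it is the direct product of its Sylow subgroups $Q_p$. Every subgroup of $Q$ is the product of its projections to these factors, and hence so is every double coset. Therefore, for some prime $p$, the homomorphism $\pi:G\to Q_p$ satisfies
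$$
\pi(g_{\sigma'})\notin\pi(Hg_\sigma K).
$$
Let $\phi:Q_p\to\mathbb F_p$ be the indicator function of $\pi(Hg_\sigma K)$, and put
$$
v(\hat\tau)=\phi(\pi(g_\tau)).
$$
By (1), $v$ is a well-defined link invariant that is constant on $E$-classes. We have $v(L)=1$ and $v(L')=0$.

It remains to show that $v$ has finite type. By (a), $G$ is a quotient of $SL(2m)/C_r$ for some $r$. A nonzero product in (b) has every $k_i<r$, so it has at least $N/r$ factors. The augmentation ideal of $\mathbb F_p[Q_p]$ is nilpotent, because $Q_p$ is a finite $p$-group. Hence $\mathbb ZSL(2m)\to\mathbb F_p[Q_p]$ kills $J_N$ for large $N$.

Every singular link is the closure of a singular string link with the same double points, and $\tau\mapsto1_m\otimes\tau$ preserves $J_N$. Thus $v(J_N)=0$.

Statement 2 follows at once. For statement 1, use also that $C_n$-equivalent links differ by an element of $J_n$. ∎

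**Proposition 2.1.** *For every $N$ there are three-component links $L,L'$ with $L-L'\in J_{N+1}$ that are not link-homotopic, and hence not $C_3$-equivalent.*

*Proof.* We may assume $N\ge2$. Let $F$ be the free subgroup of the pure braid group on three strands generated by $x=A_{13}$ and $y=A_{23}$. Let $I$ be its augmentation ideal. With $X=x-1$ and $Y=y-1$, we have
$$
\Lambda:=\mathbb ZF/I^{N+1}=\mathbb Z\langle X,Y\rangle/(\text{degree}>N).
$$
Closure induces a linear map $c:\Lambda\to M=\mathbb Z\mathcal L_3/J_{N+1}$. The group $M$ is finitely generated, so some integer $e>0$ kills its torsion.

The element $h=y^{1/2}xy^{-1/2}\in\Lambda\otimes\mathbb Q$ belongs to the Malcev completion of the image of $F$. Some positive power of $h$ therefore lies in that image. The coordinates of $h^s-x^s$ are rational polynomials in $s$ with no constant term. So we can choose an even $s>0$ such that $h^s$ is the image of a word $b\in F$ and
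$$
h^s-x^s=e\xi\quad\text{with }\xi\in\Lambda.
$$

The polynomial $a\mapsto c(y^ax^sy^{-a})\in M\otimes\mathbb Q$ is constant on $\mathbb Z$, because conjugate braids have the same closure. It is therefore constant. Taking $a=1/2$ shows that $c(\xi)$ is torsion. Hence $c(b)=c(x^s)$ in $M$.

The closures of $b$ and $x^s$ both have linking numbers $0,s,0$. The link-homotopy invariant $\bar\mu_{123}\in\mathbb Z/s$ is, up to sign, the coefficient of $XY$ in the word. This coefficient is $-s/2$ for $b$ and $0$ for $x^s$. ∎

## 3. Milnor invariants and two-component links

For Milnor invariants the construction can be made explicit. Let $\mu_I(\sigma)\in\mathbb Z$ be the Milnor invariant of a string link $\sigma$ with index sequence $I$. It has finite type, of degree $\le|I|-1$ [B2, L1]. If $\hat\sigma=\hat\tau$, then $\mu_I(\sigma)\equiv\mu_I(\tau)$ modulo the greatest common divisor of the shorter invariants $\mu_J(\sigma)$ [Mi, HL1].

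**Proposition 3.1.** *For every prime $p$, the formula*
$$
v_{I,p}(\hat\sigma)=\mu_I(\sigma)\prod_{2\le|J|<|I|}\bigl(1-\mu_J(\sigma)^{p-1}\bigr)\pmod p
$$
*defines a finite type invariant of all $m$-component links. It equals $\bar\mu_I \bmod p$ on links whose shorter Milnor invariants vanish.*

*Proof.* The product is $1$ if $p$ divides all the shorter invariants, and $0$ otherwise. By the congruence above, this condition depends only on $\hat\sigma$. When it holds, $\mu_I(\sigma)\bmod p$ also depends only on $\hat\sigma$. So the formula is well defined.

It is a polynomial in finite type invariants of string links, so it has finite type on string links, and hence on links. ∎

Thus the signs of the Milnor invariants of Brunnian links, which the quadratic forms of [HM] miss, reappear in higher degree. For example, $v_{123,3}$ distinguishes the Borromean rings from their reverse.

*Proof of Theorem B(1).* Let $\mathrm{Lie}_d$ be the degree $d$ part of the free Lie ring on two generators. Its ranks $N_d$ for $d=1,\dots,9$ are
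$$
2,\ 1,\ 2,\ 3,\ 6,\ 9,\ 18,\ 30,\ 56. \tag{2}
$$
Consider two-component links whose Milnor invariants of length $<9$ vanish. By the realization theorem [Orr, HL2], their invariants of length $9$ run through the kernel of the bracket $\mathbb Z^2\otimes\mathrm{Lie}_8\to\mathrm{Lie}_9$. This kernel is a direct summand of $(\mathbb Z^2)^{\otimes9}$ of rank $2\cdot30-56=4$.

So some such link $L$ has $\bar\mu_I(L)\not\equiv0\pmod p$ with $|I|=9$. Reversal multiplies a first nonvanishing Milnor invariant by $(-1)^{|I|}$ [Mi]. Hence
$$
v_{I,p}(\bar L)=-v_{I,p}(L)\ne v_{I,p}(L).
$$
For $m>2$, add split unknots and evaluate the invariant on the first two components. ∎

## 4. Three components and rational coefficients

We prove Theorem B(2). As above, it suffices to treat $m=3$. Like Lin [L3], we look for an invariant polynomial that changes sign under reversal.

### 4.1. Reduction to invariant theory

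Let $\mathfrak f$ be the completed free Lie algebra over $\mathbb Q$ on $x_1,x_2,x_3$. Let $\mathcal T$ be the completed space of tree Jacobi diagrams with legs colored by these variables. It is the target of the universal invariant symmetric form $\langle\ ,\ \rangle$ on $\mathfrak f$.

A derivation is *tangential* if it has the form $x_i\mapsto[w_i,x_i]$. Exponentials of tangential derivations form the group $\Gamma$ of automorphisms that send each $x_i$ to a conjugate $e^{\operatorname{ad}w_i}x_i$; see [AT]. This group acts on $\mathcal T$, and inner automorphisms act trivially. Call a function on $\mathcal T$ *odd* if it changes sign when all the $x_i$ are negated.

**Lemma 4.1.** *If there is a nonzero odd $\Gamma$-invariant polynomial $\Phi$ on $\mathcal T$, then Theorem B(2) holds.*

*Proof.* The space of rational Jacobi diagrams on three circles is the space of three-colored open Jacobi diagrams modulo the *link relations* [BGRT, §5.2]. A link relation starts from a diagram with one distinguished extra leg. It says that the sum of the attachments of this leg to all legs of color $i$ is zero. Reversing all the circles multiplies an open diagram with $\ell$ legs by $(-1)^\ell$.

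Define a linear functional $\widehat\Phi$ on forests by $\widehat\Phi(\exp S)=\Phi(S)$, and extend it by zero to diagrams containing a cycle.

Only link relations that start from a forest have terms without cycles. Write such a forest as $w\sqcup F$, where the tree $w$ carries the distinguished leg and is regarded as an element of $\mathfrak f$. The terms without cycles add up to $\pm\delta F$, where $\delta(x_i)=[w,x_i]$ and $\delta(x_j)=0$ for $j\ne i$. We have
$$
\widehat\Phi(\delta\exp S)=\tfrac d{dt}\big|_{t=0}\Phi(e^{t\delta}S)=0.
$$
The elements $\exp S$ span every truncation of the space of forests. So $\widehat\Phi$ kills the link relations.

The Kontsevich integrals $Z(L)$ of framed links span every truncation of the diagram space, and $Z$ commutes with reversal [LM]. Since $\widehat\Phi$ is nonzero and odd, some framed link has $Z(L)\ne Z(\bar L)$. Changing the framings applies the same invertible operator to both sides, so we may take them to be zero. A coefficient of $Z$ is then the required invariant. ∎

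### 4.2. Special derivations

For $S\in\mathcal T$, define $\nabla_iS\in\mathfrak f$ as follows: with a new variable $u$, the part of $S(\dots,x_i+u,\dots)$ linear in $u$ is $\langle u,\nabla_iS\rangle$.

Let $\mathfrak f_2$ be the completed free Lie algebra on $x_1,x_2$. Let $\mathfrak s=\prod_{d\ge1}\mathfrak s_d$ be the Lie algebra of its tangential derivations that kill $x_1+x_2$. The part $\mathfrak s_1$ is spanned by $\operatorname{ad}(x_1+x_2)$ and is central.

For $d\ge2$, the formula
$$
D_f(x_i)=[\nabla_if,x_i]
$$
identifies trees $f$ in $x_1,x_2$ having $d+1$ legs with $\mathfrak s_d$, and $\dim\mathfrak s_d=2N_d-N_{d+1}$ [HMa, AT]. By (2), the dimensions for $d=2,\dots,8$ are
$$
0,\ 1,\ 0,\ 3,\ 0,\ 6,\ 4.
$$
The degree $8$ part of $[\mathfrak s,\mathfrak s]$ is therefore $[\mathfrak s_3,\mathfrak s_5]$, which has dimension at most $3$. So we may fix a nonzero functional $\lambda$ on $\mathfrak s$ that is supported in degree $8$ and kills commutators.

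### 4.3. A normal form

Put $z=x_1+x_2+x_3$ and $s=\frac12\langle z,z\rangle$. Let $\mathcal X\subset\mathcal T$ be the set of series whose two-leg part is $s$. It is preserved by $\Gamma$. A *normal form* is an element $s+f\in\mathcal X$ in which $f$ involves only $x_1$ and $x_2$.

**Lemma 4.2.** *Every $S\in\mathcal X$ is $\Gamma$-equivalent to a normal form $s+f_S$, which can be chosen with coefficients polynomial in $S$.*

*Proof.* Use $x_1,x_2,z$ as generators. A tree with $k\ge3$ legs that involves $z$ can be written as
$$
\langle z,[w_1,x_1]+[w_2,x_2]+[w_3,z]\rangle=\langle z,[w_1,x_1]+[w_2,x_2]\rangle=\delta s.
$$
Here $\delta(x_1)=[w_1,x_1]$, $\delta(x_2)=[w_2,x_2]$ and $\delta(x_3)=0$.

Thus the $k$-leg part of $S$ is $f_k+\delta s$, where $f_k$ involves only $x_1,x_2$, and $\delta$ may be chosen to depend linearly on that part. Applying $e^{-\delta}$ removes $\delta s$ and otherwise changes only terms with more than $k$ legs. Proceed by induction on $k$. ∎

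**Lemma 4.3.** *If two normal forms $s+f$ and $s+f'$ are $\Gamma$-equivalent, then $\lambda(D_f)=\lambda(D_{f'})$.*

*Proof.* For $S\in\mathcal T$, let $I_S\subset\mathfrak f$ be the closed ideal generated by the elements $[x_i,\nabla_iS]$. We first show that $I_{\gamma S}=\gamma I_S$ for $\gamma\in\Gamma$.

Let $u$ be a new variable. Let $\delta$ be the derivation that sends $x_i$ to $[u,x_i]$ and kills the other generators. Since $\gamma x_j$ is conjugate to $x_j$, we have $\delta(\gamma x_j)=[u_j,\gamma x_j]$ for some $u_j$ linear in $u$. The chain rule gives
$$
\langle u,[x_i,\nabla_i(\gamma S)]\rangle=\delta(\gamma S)=\sum_j\langle u_j,\gamma[x_j,\nabla_jS]\rangle .
$$
By invariance of the form, the right side is $\langle u,a\rangle$ with $a\in\gamma I_S$. Thus $I_{\gamma S}\subset\gamma I_S$. The same argument for $\gamma^{-1}$ gives equality.

For $S=s+f$, the relations say that $[z,x_i]=-D_f(x_i)$ for $i=1,2$, and that $[z,x_3]=0$. The last relation follows from the first two, since $D_f(x_1+x_2)=0$. Hence
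$$
\mathfrak f/I_{s+f}=\mathfrak f_2\rtimes\mathbb Qz .
$$
In this quotient $x_3$ acts on $\mathfrak f_2$ as $-E_f$, where $E_f=\operatorname{ad}(x_1+x_2)+D_f\in\mathfrak s$.

Now suppose $\gamma(s+f)=s+f'$. After composing with an inner automorphism, we may assume $\gamma x_3=x_3$. The induced isomorphism of quotients preserves the closed ideal $\mathfrak f_2$ generated by $x_1,x_2$. It restricts to an automorphism $\alpha$ of $\mathfrak f_2$ with
$$
\alpha E_f\alpha^{-1}=E_{f'} .
$$
Every element of $\mathfrak f/I_{s+f'}$ acts on $\mathfrak f_2$ by a tangential derivation. So $\alpha x_i$ is conjugate to $x_i$ within $\mathfrak f_2$.

The lowest term of a nonzero element of $\ker E_{f'}$ commutes with $x_1+x_2$, and so is a multiple of it. It follows that $\ker E_{f'}=\mathbb Q(x_1+x_2)$, and hence that $\alpha$ fixes $x_1+x_2$. Therefore $\alpha=e^D$ with $D\in\mathfrak s$. Finally,
$$
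D_{f'}-D_f=(e^{\operatorname{ad}D}-1)E_f
$$
is a sum of commutators, which $\lambda$ kills. ∎

*Proof of Theorem B(2).* By Lemmas 4.2 and 4.3,
$$
\Phi_0(S)=\lambda(D_{f_S})
$$
is a nonzero $\Gamma$-invariant polynomial on $\mathcal X$. Negating the $x_i$ normalizes $\Gamma$, fixes $s$, and negates trees with nine legs. So $\Phi_0$ is odd.

It remains to extend $\Phi_0$ to $\mathcal T$. Choose coordinates on $\mathcal T$ that are homogeneous in each color, and let $l_{ij}$ be the coefficient of $\langle x_i,x_j\rangle$. On $\mathcal X$ we have $l_{12}=l_{13}=l_{23}=1$.

Each monomial of $\Phi_0$ has total leg counts $(n_1,n_2,n_3)$ with odd sum. Fix a large odd integer $N$, and multiply that monomial by
$$
l_{23}^{(N+n_1-n_2-n_3)/2}\;l_{13}^{(N-n_1+n_2-n_3)/2}\;l_{12}^{(N-n_1-n_2+n_3)/2}.
$$
The sum $\Phi$ of the resulting monomials restricts to $\Phi_0$ and does not involve the $l_{ii}$. It has weight $(N,N,N)$ under the rescalings $x_i\mapsto t_ix_i$. In particular it is nonzero and odd.

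The rescalings normalize $\Gamma$, and $\Gamma$ fixes each $\langle x_i,x_i\rangle$. So $\Phi$ is $\Gamma$-invariant on every rescaling of $\mathcal X+\sum_i\mathbb Q\langle x_i,x_i\rangle$. The union of these sets is Zariski dense, so $\Phi$ is $\Gamma$-invariant. Lemma 4.1 applies. ∎

## 5. Non-reversible chord diagrams

We regard the legs of a Jacobi diagram as polynomials on its edges, as in [MO, Ku]. In characteristic $p$, the eigenvalues of a single derivation can contain a finite additive group of rank two. We twist a matrix algebra by a symplectic form on that group, and show that reversal changes the sign of the twist.

### 5.1. The Lie algebra

Let $p$ be odd, let $k=\mathbb F_{p^4}$, and let $R=k[\epsilon]/(\epsilon^2)$. Choose an $\mathbb F_p$-basis $a,b,c_1,c_2$ of $k$, and set $c_0=0$. Put $A=\mathbb F_pa+\mathbb F_pb$. Let $\beta:A\times A\to\mathbb F_p$ be the alternating bilinear form with $\beta(a,b)=1$.

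Let $E$ be the free $R$-module with basis $e_{ij}^u$, where $i,j\in\mathbb Z/3$ and $u\in A$. Define
$$
e_{ij}^u\,e_{lm}^v=\delta_{jl}\bigl(1+\epsilon\beta(u,v)\bigr)e_{im}^{u+v},
\qquad
\tau(e_{ij}^u)=\delta_{ij}\delta_{u,0}.
$$
The product is associative because $\beta$ is bilinear. The form $\langle x,y\rangle=\tau(xy)$ is symmetric and invariant. The basis vector dual to $e_{ij}^u$ is $(e_{ij}^u)^*=e_{ji}^{-u}$. The formula
$$
\partial e_{ij}^u=(u+c_i-c_j)\,e_{ij}^u
$$
defines a derivation of $E$ that is skew for this form.

Now form the double extension [MR]
$$
\mathfrak g=E\oplus Rd\oplus Rz .
$$
Here $z$ is central, and for $x,y\in E$,
$$
[d,x]=\partial x,\qquad [x,y]=xy-yx+\langle\partial x,y\rangle z .
$$
Extend the form by making $d$ and $z$ isotropic and orthogonal to $E$, with $\langle d,z\rangle=1$. Then $\mathfrak g$ is a Lie algebra, free of finite rank over $R$, with a unimodular invariant symmetric form.

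The basis $\{e_{ij}^u,d,z\}$ consists of eigenvectors of $\operatorname{ad}d$. We call their eigenvalues *weights*. The six elements $c_i-c_j$ with $i\ne j$ are distinct and nonzero modulo $A$. Hence there are exactly $7p^2$ weights, and for $i\ne j$ the vector $e_{ij}^u$ is the only basis vector of its weight.

### 5.2. A diagram with an odd number of legs

For an open Jacobi diagram $X$, let $X(d)\in R$ be its usual Lie algebra evaluation. We place $\langle[\ ,\ ],\ \rangle$ at each trivalent vertex, contract along the edges, and insert $d$ at every leg.

**Proposition 5.1.** *There is a diagram $X$ with $X(d)\ne0$, obtained by attaching an odd number $\ell\le4(7p^2-1)$ of legs to the graph $K_{3,3}$.*

*Proof.* Index the black vertices of $K_{3,3}$ by $r\in\mathbb Z/3$, the white vertices by $s\in\mathbb Z/3$, and the edges by $(r,s)$. Order the edges at each vertex by the other index.

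For $\mathbf n=(n_{rs})_{r,s\in\{0,1\}}$, let $X_{\mathbf n}$ have $n_{rs}$ legs on the edge $(r,s)$. Orient the new vertices so that each leg applies $\operatorname{ad}d$ to the vector at the black end.

Given four polynomials $f_{rs}\in k[T]$, with $r,s\in\{0,1\}$, define
$$
F(f)=\sum_{(x_{rs})}\ \prod_{r,s\in\{0,1\}}f_{rs}(\operatorname{wt}x_{rs})\ \prod_r\langle[x_{r0},x_{r1}],x_{r2}\rangle\ \prod_s\langle[x_{0s}^*,x_{1s}^*],x_{2s}^*\rangle .
$$
The sum runs over all labelings of the nine edges by basis vectors. The function $F$ is multilinear, and its value on the monomials $T^{n_{rs}}$ is $X_{\mathbf n}(d)$. A labeling contributes only if its $3\times3$ matrix of weights has zero row and column sums.

Consider the matrix
$$
(u_{rs})=\begin{pmatrix}a&b&-a-b\\0&0&0\\-a&-b&a+b\end{pmatrix}
$$
and the labeling $x_{rs}=e_{s-r,\,s-r+1}^{u_{rs}}$. Its weights $\lambda_{rs}$ have zero row and column sums. For $r,s\in\{0,1\}$, choose $f_{rs}$ of degree $<7p^2$ that equals $1$ at $\lambda_{rs}$ and $0$ at every other weight.

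The four prescribed weights determine the other five, and each of the nine weights determines its basis vector. So only the labeling $(x_{rs})$ contributes to $F(f)$. Likewise, only the labeling $(x_{rs}^*)$ contributes to $F(f(-T))$.

For the first labeling, $x_{r1}x_{r0}=0$ and $x_{1s}^*x_{0s}^*=0$. The vertex factors are therefore
$$
\tau(x_{r0}x_{r1}x_{r2})=1+\epsilon\beta(u_{r0},u_{r1}),
\qquad
\tau(x_{0s}^*x_{1s}^*x_{2s}^*)=1+\epsilon\beta(u_{0s},u_{1s}).
$$
The black vertices give $1+\epsilon$, $1$ and $1+\epsilon$. The white vertices all give $1$.

For the second labeling, the other term of each commutator survives. Each factor $1+\epsilon\beta(u,v)$ is replaced by $-(1-\epsilon\beta(u,v))$. There are six vertices, so
$$
F(f)=1+2\epsilon,\qquad F(f(-T))=1-2\epsilon .
$$
These values differ because $p$ is odd. Expanding the $f_{rs}$ in monomials, we conclude that $X_{\mathbf n}(d)\ne0$ for some $\mathbf n$ with odd sum and with all $n_{rs}<7p^2$. ∎

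By Kuperberg's theorem [Ku], this four-loop diagram vanishes over $\mathbb Q$. In the group of open Jacobi diagrams it is thus a torsion element of order divisible by $p$.

### 5.3. Passing to the circle

The usual symmetrization of legs divides by $\ell!$ and is not available here. We use the filtration of the enveloping algebra $U=U(\mathfrak g)$ instead.

*Proof of Theorem C.* Let $W$ be the universal weight system of $\mathfrak g$ [CDM, Chapter 6]. It places the Casimir tensor on each chord and multiplies the entries in order along the circle. Its values lie in the center of $U$, and it satisfies the four-term and STU relations. This construction involves no division and is valid over $R$.

Let $\Omega\in U$ be the Casimir element, and let $S$ be the antipode of $U$. We need two properties of $W$:

- A diagram with an isolated chord is sent into $\Omega U$. So $W$ induces a homomorphism $\mathcal A_n\to U/\Omega U$.
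- We have $W(\bar C)=S(W(C))$, because $S$ reverses words of even length without changing their sign.

Attach the legs of the diagram $X$ from Proposition 5.1 to the circle in any order. Expand the result by STU into an integer combination $\xi$ of chord diagrams. These have $n=\ell+3<28p^2$ chords.

Since $\mathfrak g$ is a free $R$-module, the Poincaré–Birkhoff–Witt theorem gives $\operatorname{gr}U=\operatorname{Sym}(\mathfrak g)$. We evaluate elements of $\operatorname{Sym}(\mathfrak g)$ at $d$ by means of the form.

The element $W(\xi)$ has filtration $\le\ell$. Its symbol $P\in\operatorname{Sym}^\ell(\mathfrak g)$ satisfies $P(d)=X(d)\ne0$. The antipode acts on $\operatorname{Sym}^\ell(\mathfrak g)$ by $(-1)^\ell=-1$. Hence the leading symbol of $W(\xi-\bar\xi)$ is $2P$, which does not vanish at $d$.

The symbol $q$ of $\Omega$ is a polynomial over $R$ that is nonzero modulo $\epsilon$, so it is not a zero divisor. The leading symbol of every nonzero element of $\Omega U$ is therefore a multiple of $q$. But $q(d)=\langle d,d\rangle=0$. It follows that
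$$
W(\xi-\bar\xi)\notin\Omega U .
$$
Choose an $\mathbb F_p$-linear functional on $U/\Omega U$ that is nonzero on this element, and let $w$ be its composite with $W$. Then $w(\xi)\ne w(\bar\xi)$. So $w(C)\ne w(\bar C)$ for some chord diagram $C$ occurring in $\xi$. ∎

*Proof of Corollary D.* The element $C-\bar C$ is nonzero in $\mathcal A_n/p\mathcal A_n$, and the map $\mathcal A_n\to J_n/J_{n+1}$ commutes with reversal.

Suppose that rational invariants do not detect knot orientation. Then reversal acts trivially on $(J_n/J_{n+1})\otimes\mathbb Q\cong\mathcal A_n\otimes\mathbb Q$. So $C-\bar C$ is torsion, and its order is divisible by $p$.

Suppose that no finite type invariant detects knot orientation. Then reversal acts trivially on $J_n/J_{n+1}$, so $C-\bar C$ is a nonzero element of the kernel. ∎
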